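\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{crl}[thrm]{Corollary}
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{defn}[thrm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thrm]{Remark}
\newtheorem{exam}[thrm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ot}{\otimes}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\hf}{\tfrac12}
\newcommand{\bq}{{\bm q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Completeness for orthogonal and symplectic open spin chains]{Completeness of the Bethe ansatz for orthogonal and symplectic open spin chains with free ends}
\author{Claude}
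\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the spectrum of the fundamental $\mathfrak{so}_N$- and $\mathfrak{sp}_N$-symmetric open spin chains with free ends, the homogeneous chains included. For all non-resonant inhomogeneities, the eigenvalues of the transfer matrix are exactly those given by regular solutions of the nested Bethe equations. They are in bijection with the orbits of polynomial solutions of a system of bilinear difference equations. For imaginary or zero inhomogeneities we prove that the transfer matrix has simple spectrum on every multiplicity space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Bethe ansatz turns solutions of a system of algebraic equations into eigenvectors of a transfer matrix. It does not by itself show that the vectors are non-zero, that every eigenvalue is reached, or that the eigenvalues distinguish the states. These questions form the completeness problem. They are most delicate for the homogeneous chain, which carries the local Hamiltonian: there Bethe roots may be singular, and arguments that rely on generic parameters do not apply.

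For periodic chains of type A the problem is well understood. Mukhin, Tarasov and Varchenko proved that the Bethe algebra of the homogeneous Heisenberg chain has simple spectrum \cite{MTV1}. Higher rank and superalgebras were treated in \cite{MTV3,CLV}. For the open spin-$\frac12$ chain, separation of variables gives completeness at generic inhomogeneities \cite{KMN}, and a $Q$-system was proposed in \cite{BGJN}. Outside type A, completeness is known for the Gaudin model \cite{FFR,LMV,Ry}. For periodic $\mathfrak{so}_{2n}$ chains a description of the spectrum by polynomial $Q$-systems was developed in \cite{FFK,ESV} and made into a precise conjecture in \cite{EV}. For orthogonal and symplectic open chains, eigenvalues were obtained by the analytical Bethe ansatz in \cite{AACDFR}, and Bethe vectors were constructed by Gombor and Palla \cite{GoPa} and by Gerrard and Regelskis \cite{GR}. The latter paper, which is our starting point, recalls completeness as a general conjecture.

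Here we solve the completeness problem for the fundamental open chains of types $B_n$ ($n\ge2$), $C_n$ ($n\ge3$) and $D_n$ ($n\ge4$) with free ends, of any length. Theorem~\ref{T:complete} says that a function is an eigenvalue of the transfer matrix if and only if it comes from a regular solution of the Bethe equations. It also puts the eigenvalues in bijection with the orbits of certain vector-valued polynomials, which we call $Q$-vectors. Theorem~\ref{T:simple} says that for imaginary inhomogeneities every eigenspace is an irreducible representation of the symmetry group, apart from a pairing of $U$ with $U\ot\det$ in type D. Both theorems apply to the homogeneous chain. Free ends means that both reflection matrices are the identity; for even $N$ this is type CD0 of \cite{GR}. We do not treat the other boundary types or the fused sites considered there.

The main idea is that the spectrum is Lagrangian in a strong sense. A Bethe solution amounts to a $Q$-vector together with an isotropic flag. A general flag removes all singular roots, so near every point the spectrum is governed by a Yang--Yang function \cite{YY}. The derivatives of this function in the inhomogeneities determine the $Q$-vector, and we show that this is incompatible with a crossing of real eigenvalues. In type D the $Q$-vector can fall into a hyperplane. This case needs a second order argument and a bound on the signature of a Gram matrix.

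Several ingredients have predecessors. The correspondence between Bethe solutions and flags is due to Mukhin and Varchenko \cite{MV}; see also \cite{LuMu}. In type D our bilinear equations are an open version of the orthogonality relations of \cite{FFK,ESV}, and the dimension $2n+2$ in type C appears in \cite{KOSY}. Our nesting, with two magnons on one site, is a matrix product form \cite{AL} of the one in \cite{MaRa}. The use of conjugate pairs of inhomogeneities follows \cite{MTV2}. The number of solutions in the Gaudin limit is taken from Lu, Mukhin and Varchenko \cite{LMV}.

Section~2 defines the chains and the Bethe equations. Section~3 studies $Q$-vectors. Section~4 constructs eigenvectors and treats generic chains. The main theorems are proved in Section~5.

\section{Preliminaries and definitions}

\subsection{Lie algebras and matrix operators}

Let $V=\C^N$ carry a symmetric or skew-symmetric form whose matrix is antidiagonal, with $(e_i,e_{N+1-i})=1$ for $2i\le N+1$. Its isometry group is $G=O_N$ or $Sp_N$. Upper signs refer to the orthogonal case. Put $n=\lfloor N/2\rfloor$ and $\ka=N/2\mp1$. For $i\le n$ the weights $\epsilon_i$ of $e_i$ are orthonormal. The simple roots are $\al_1,\dots,\al_n$, the half-sum of the positive roots is $\rho$, and we set $\al_0=-\epsilon_1$.

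Primed symbols refer to $V'=\mathrm{span}(e_2,\dots,e_{N-1})$, so that $\ka'=\ka-1$. Our inductions descend to the \emph{base cases} $B_1$, $C_1$ and $D_2$. The lower bounds on $n$ from the Introduction are imposed from Section~\ref{sec:generic} onwards.

Let $P$ be the flip on $V\ot V$ and write $\langle x\ot x'\rangle=(x,x')$. Let $\Omega$ be the invariant tensor with $\langle\Omega\rangle=N$ and put $Q=\Omega\langle\,\cdot\,\rangle$. We use
\[
R(u)=1-\frac Pu+\frac Q{u-\ka},\qquad \check R(u)=\frac u{u-1}PR(u).
\]

\subsection{The transfer matrix}

For $z\in\C^\ell$ the transfer matrix on $M=V^{\ot\ell}$ is
\[
t(u)=\tr_0R_{01}(u-z_1)\cdots R_{0\ell}(u-z_\ell)\,R_{0\ell}(u+z_\ell)\cdots R_{01}(u+z_1).
\]
Put
\[
q_0(u)=\prod_k(u^2-z_k^2)=u^{2\ell}+\sum_{j=1}^\ell\zeta_ju^{2\ell-2j},\qquad p(u)=u\,q_0(u).
\]
The operators $t(u)$ commute with each other and with $G$, and $t(\ka-u)=t(u)$ \cite{Sk,AACDFR,GR}. By an eigenvalue we mean a joint eigenvalue $\La(u)$. It satisfies
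\begin{equation}\label{La1}
q_0(u)q_0(u-\ka)\La(u)\in\C[u],\qquad \La(\ka-u)=\La(u),\qquad\La(\infty)=N .
\end{equation}
We take the coefficients of this polynomial as coordinates of $\La$. Expanding the product shows that on a summand of highest weight $\nu$
\begin{equation}\label{Cas}
t(u)=N+\big(4(\nu,\nu+2\rho)+\mathrm{const}\big)u^{-2}+O(u^{-3}),
\end{equation}
where the constant depends only on $G$ and $\ell$.

Let $W_\ell$ be the group of signed permutations. The operator $t(u)$ is even in $z_\ell$, and conjugation by $\check R_{i,i+1}(z_{i+1}-z_i)$ interchanges $z_i$ and $z_{i+1}$. Hence the spectrum depends only on $\zeta$. We use freely that the eigenvalues on each isotypic component, counted with algebraic multiplicity, vary continuously.

Call $z$ \emph{separated} if the numbers $0,\pm z_1,\dots,\pm z_\ell$ are pairwise incongruent modulo $\frac14\Z$. For such $z$, a \emph{wave function with multiplier $\chi$} is a map $\psi:W_\ell z\to M$ which is even in its last argument and satisfies
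\[
\psi(\dots,x_{i+1},x_i,\dots)=\check R_{i,i+1}(x_{i+1}-x_i)\psi(x),\qquad \psi(x)=\chi(x_1)\psi(-x_1,x_2,\dots).
\]

\begin{lemma}\label{L:wave}
The map $\psi\mapsto\psi(z)$ identifies the wave functions with multiplier $\chi$ with the eigenvectors whose eigenvalue satisfies
\begin{equation}\label{La2}
q_0(u)\La(u)\equiv g(u)\,q_0(u-1)\,\chi(u)\mod q_0(u),\qquad g(u)=\frac{(2u-2\ka)(2u-\ka\mp1)}{(2u-1)(2u-\ka)}.
\end{equation}
\end{lemma}

\begin{proof}
The matrices $\check R(u)$ commute and satisfy unitarity and the Yang--Baxter equation. Hence any vector $\psi(z)$ extends uniquely to a map satisfying all the conditions but the last. Taking the residue of $R_{01}(u-z_1)$ and computing the scalar $\tr_0P_{01}R_{01}(2z_1)$ gives $(q_0t)(z_1)=g(z_1)q_0(z_1-1)K$, where
\begin{equation}\label{K}
K=\check R_{12}(z_1-z_2)\cdots\check R_{\ell-1,\ell}(z_1-z_\ell)\,\check R_{\ell-1,\ell}(z_1+z_\ell)\cdots\check R_{12}(z_1+z_2).
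\end{equation}
This operator sends $\psi(-z_1,z_2,\dots)$ to $\psi(z)$. The same holds at every point of $W_\ell z$, and by crossing symmetry $t(u)-N$ is a linear combination of its residues at the points $\pm z_k$.
\end{proof}

\subsection{Bethe equations}

An even polynomial $q$ is \emph{non-resonant} if no two distinct zeros of $uq(u)$ are congruent modulo $\frac14\Z$. Multiple zeros are allowed, so $q_0$ is non-resonant whenever $z\in(i\mathbb R)^\ell$. For fixed degree this is an open condition. We assume throughout that $q_0$ is non-resonant.

Let $\bq=(q_1,\dots,q_n)$ with $q_i=\prod_{a=1}^{m_i}(u^2-v_{ia}^2)$. Put $v_{0k}=z_k$ and $\beta_{ij}=\frac12(\al_i,\al_j)$. The Bethe equations are
\begin{equation}\label{BE}
B_{ia}:=\prod_{(j,b)\ne(i,a)}\frac{(v_{ia}+\beta_{ij})^2-v_{jb}^2}{(v_{ia}-\beta_{ij})^2-v_{jb}^2}=1\qquad(1\le i\le n),
\end{equation}
where $j$ runs over the indices $0,\dots,n$ with $\beta_{ij}\neq0$.

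\begin{defn}
A solution $\bq$ is \emph{regular} if $q_1,\dots,q_n$ are non-resonant with simple zeros, and no zero of $q_i$ is congruent modulo $\frac14\Z$ to a zero of $q_j$ when $0\le i<j\le n$ and $\beta_{ij}\ne0$. Its \emph{weight} is $\mu=\ell\epsilon_1-\sum m_i\al_i$. We write $\La_\bq$ for the unique function satisfying \eqref{La1} and \eqref{La2} with
\[
\chi=\chi_\bq:=\prod_{i=1}^n\frac{q_i(u-\beta_{0i})}{q_i(u+\beta_{0i})} .
\]
\end{defn}

Outside the base cases, the equations with $i\ge2$ say that $\bq'=(q_2,\dots,q_n)$ is a solution for $V'$ with $q=q_1$ in place of $q_0$. With $\chi'=\chi_{\bq'}$, those with $i=1$ read
\begin{equation}\label{BE1}
\chi'(v)\,\frac{p(v+\hf)}{p(v-\hf)}=-\frac{q(v+1)}{q(v-1)}\qquad\text{whenever }q(v)=0 .
\end{equation}
In type D we let $\bq^*$ be $\bq$ with $q_{n-1}$ and $q_n$ interchanged.

\section{Bilinear form of the Bethe equations}

\subsection{$Q$-vectors}

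Define a space $E$ with a non-degenerate form and an isometry $\si$ as follows.
\begin{itemize}
\item Type $B_n$: $E=\C^{2n}$, the form is skew-symmetric and $\si=1$.
\item Type $C_n$: $E=\C^{2n+2}$, the form is symmetric and $\si$ is a reflection.
\item Type $D_n$: $E=\C^{2n}$, the form is symmetric and $\si=1$.
\end{itemize}
Let $H$ be the group of isometries commuting with $\si$. Put $\eta=-1$ in type B and $\eta=1$ otherwise. For a polynomial $y:\C\to E$ and $k\in\ka+\Z$ set
\[
s_k(x)=\big(y(x+k),\si^ky(x)\big),\qquad r(x)=(x+\tfrac\ka2)^{\pm1}\prod_{j=1}^{2\ka-1}(x+\tfrac j2),
\]
where all powers of $\si$ are $1$ in type B. Note that $r$ is a polynomial of degree at most $2n$.

\begin{defn}
A \emph{$Q$-vector} for $q_0$ is a polynomial $y:\C\to E$ without zeros such that
\begin{itemize}
\item[(Q1)] $y(-u)=\si^ny(u)$, and $y(\frac j2)=\si^jy(-\frac j2)$ for $1\le j\le n$;
\item[(Q2)] $y(u+\hf)\wedge\si y(u-\hf)$ is divisible by $p(u)$;
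\item[(Q3)] $s_k=0$ for $|k|<\ka$, and $s_\ka(x)=c\,q_0(x+\hf)\,q_0(x+\ka-\hf)\,r(x)$ with a constant $c\ne0$.
\end{itemize}
It is \emph{normalised} if $c=1$.
\end{defn}

For $\ka\ge1$ the absence of zeros follows from (Q3). Indeed, if $y(x)=0$ then $s_\ka(x)=s_\ka(x-\ka)=0$. Every zero of $s_\ka$ is a zero of $p$ minus an element of $[\frac12,\ka-\frac12]\cap\frac14\Z$, so this contradicts non-resonance.

By (Q2) there is a unit $\chi_y$ modulo $p$ such that
\begin{equation}\label{chi}
y(u+\hf)\equiv\chi_y(u)\,\si y(u-\hf)\mod p(u).
\end{equation}
By (Q1) we have
\begin{equation}\label{mirror}
s_k(-x-k)=\eta\,s_k(x).
\end{equation}
The second part of (Q1) matters only in type C. There it says that the component $\xi$ of $y$ along the line on which $\si=-1$ vanishes at the $n$ points $\frac{1-n}2,\frac{3-n}2,\dots,\frac{n-1}2$.

\begin{exam}\label{E:base}
In the base cases, $Q$-vectors are given by even polynomials $\varphi:\C\to\C^2$ without zeros which satisfy
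\begin{equation}\label{Wr}
\varphi(u+\tfrac\delta2)\wedge\varphi(u-\tfrac\delta2)=\mathrm{const}\cdot W(u)\neq0 .
\end{equation}

For $B_1$ we have $y=\varphi$, $\delta=\frac12$ and $W=uq_0(u-\frac14)q_0(u+\frac14)$. Condition (Q2) follows from this, since $\varphi(u\pm\frac12)$ are both proportional to $\varphi(u)$ modulo $q_0$ and their wedge product is odd.

For $D_2$ identify $E$ with $\C^2\ot\C^2$. Since $y$ is isotropic, $y=\varphi_1\ot\varphi_2$. By (Q2) and (Q3) both factors satisfy \eqref{Wr} with $\delta=1$ and $W=p$.

For $C_1$ use the same identification, with $\si$ the flip. The equations $s_0=s_1=0$ give $y=\varphi(u+\frac12)\ot\varphi(u-\frac12)$ up to $\si$. The formula for $s_2$ then gives \eqref{Wr} with $\delta=2$ and $W=p$.
\end{exam}

\subsection{Nesting}

The following consequence of partial fractions will be used repeatedly. Let $q$ be non-resonant with simple zeros $v$, and let $\delta\in\{\frac12,1,2\}$. Let $f$ be a rational vector function whose poles are simple and lie among the points $v\pm\frac\delta2$. Then the equation $w(u+\frac\delta2)-\si w(u-\frac\delta2)=f(u)$ has a solution with $qw$ polynomial if and only if
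\begin{equation}\label{sum}
\Res_{v+\delta/2}f=-\si\Res_{v-\delta/2}f\qquad\text{for all }v .
\end{equation}
If $f(-u)=-\si^{n-1}f(u)$, averaging gives a solution with $w(-u)=\si^nw(u)$.

Suppose that we are not in a base case. Choose $\si$-invariant isotropic vectors $e,e^*$ with $(e,e^*)=1$, and let $E'$ be their orthogonal complement. Write
\begin{equation}\label{split}
y=q\,(e^*+w+\theta e),\qquad q=(e,y),\quad w(u)\in E',
\end{equation}
and define $y'$ by
\begin{equation}\label{red}
w(u+\hf)-\si w(u-\hf)=h(u)\,y'(u),\qquad h(u)=\frac{p(u)}{q(u+\hf)q(u-\hf)} .
\end{equation}
We say that a regular solution $\bq$ is \emph{associated} with $y$ if, for some $e$, we have $q=q_1$, the function $y'$ is a $Q$-vector for $q$, and $\bq'$ is associated with $y'$. In the base cases this means that each $q_i$ is a linear form evaluated on the corresponding $\varphi$. Constant factors in the $q_i$ are ignored. By \eqref{chi}, association implies $\chi_y\equiv\chi_\bq$ modulo $p$. The words \emph{very general} mean outside a countable union of proper subvarieties.

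\begin{prop}\label{P:nest}
(i) For any $Q$-vector, very general choices of the vectors $e$ and of the linear forms give an associated regular solution. Its weight satisfies $(\mu+\rho,\al_i)\le0$ for all $i\ge1$.

(ii) Every regular solution is associated with a $Q$-vector, of degree bounded in terms of $N$, $\ell$ and the $m_i$.
\end{prop}

\begin{proof}
In a base case, evaluating \eqref{Wr} at $v\pm\frac\delta2$ gives \eqref{BE}. Conversely, \eqref{BE} is the condition \eqref{sum}, with $\si=1$, for $f=W(u)/(q_i(u+\frac\delta2)q_i(u-\frac\delta2))$. We may then take $\varphi=(q_i,q_iw)$.

In the other cases put
\[
F_k(x)=\frac{s_k(x)}{q(x+k)q(x)}=\theta(x+k)+\eta\theta(x)+(w(x+k),\si^kw(x)).
\]
Then \eqref{red} gives
\begin{equation}\label{rec}
F_{k+1}(x)+F_{k-1}(x+1)-F_k(x)-F_k(x+1)=-h(x+k+\hf)\,h(x+\hf)\,s'_k(x+\hf).
\end{equation}
Note also that $r(x)=(x+\frac12)(x+\ka-\frac12)\,r'(x+\frac12)$, where $r'$ is the polynomial $r$ for $V'$.

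(i) The $\si$-invariant part $y_+$ of $y$ has no zeros, since $(y,y)=0$. It is not constant, since $s_\ka$ is not. Hence for a fixed $\delta\neq0$ the vectors $y_+(x)$ and $y_+(x+\delta)$ are independent for all but finitely many $x$. The same holds for $y_+$ and its derivative. The space $E^\si$ is symplectic or has dimension at least $5$, so orthogonality to two independent vectors has codimension two in its isotropic cone. Therefore, for very general $e$, the polynomial $q$ is non-resonant and its zeros are simple and avoid any prescribed countable set. The same argument applies to linear forms in $\varphi$.

By \eqref{chi}, $y'$ is a polynomial. It satisfies (Q3) by \eqref{rec}, and (Q1) by \eqref{red}; for even $n$ the zero of $\xi'$ at the origin follows from parity. Condition \eqref{sum} for $f=hy'$ gives (Q2) for $y'$ at the zeros of $q$, and (Q1) gives it at the origin.

Only for $\ka'=\frac12$ must we check that $y'$ has no zeros. By (Q3) such a zero would be a zero $v$ of $q$. For general $e$ the vectors $y(v\pm\frac12)$ are independent, and $e$ would lie in the plane they span. These planes sweep out at most three dimensions in $E=\C^4$, so a general $e$ avoids them.

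Now \eqref{sum} for $f=hy'$ is precisely \eqref{BE1} with $\chi'=\chi_{y'}$, and induction gives a regular solution.

Let $e'\in E'$ be a general $\si$-invariant isotropic vector. Then $\tilde q=(e',y)$ has degree at most $\deg q=2m_1$, and
\begin{equation}\label{QQ}
p(u)\,(e',y'(u))=q(u-\hf)\tilde q(u+\hf)-q(u+\hf)\tilde q(u-\hf).
\end{equation}
Hence $2\ell+1+\deg(e',y')\le4m_1-1$. Since $\deg(e',y')=-2\sum_{j\ge2}m_j(\al_j,\al_1)$, this says $(\mu+\rho,\al_1)\le0$. In the base cases one uses \eqref{Wr} in the same way.

(ii) By induction we have $y'$. By \eqref{BE1} and \eqref{sum} we can solve \eqref{red} with $qw$ polynomial and $w(-u)=\si^nw(u)$. The residue of $w$ at $v$ is proportional to $y'(v-\frac12)$.

If $\eta=1$, put $\theta=-\frac12(w,w)$. Its poles are simple because $y'$ is isotropic. If $\eta=-1$, solve $\theta(x+\frac12)-\theta(x)=-(w(x+\frac12),w(x))$ with $\theta$ even. Here \eqref{sum} requires $(y'(v),y'(v-\frac12))=0$, which follows from (Q3) for $y'$.

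Now \eqref{split} defines a polynomial $y$ with $F_0=0$, respectively $F_{\pm1/2}=0$, and \eqref{rec} gives (Q3). Both $w(u+\frac12)-\si w(u-\frac12)$ and $\theta(u+\frac12)-\theta(u-\frac12)$ vanish modulo $p$, which gives (Q2). In type C we have $\xi(0)=0$ for odd $n$ by parity, and $\xi(\pm\frac12)=0$ for even $n$ by \eqref{red} at $u=0$. The remaining zeros required in (Q1) follow from \eqref{red} and the zeros of $\xi'$.
\end{proof}

\begin{rmk}\label{R:real}
If $q_0$ and $\bq$ are real and the type is D, the construction in (ii) takes place in a real form of $E$ of signature $(n,n)$.
\end{rmk}

\subsection{The eigenvalue of a $Q$-vector}

Define
\[
\La_y(u)=g(u)\,\frac{q_0(u-1)}{q_0(u)}\,\frac{s_{\ka+1}(u-\ka-\frac12)}{s_\ka(u-\ka-\frac12)} .
\]

\begin{lemma}\label{L:eig}
(i) The limits $c_k=\lim_{x\to\infty}s_k(x)/s_\ka(x)$ exist and depend only on $G$ and $k$. We have $c_{\ka+1}=N$, and in type D $c_k$ is a polynomial in $k$ of degree $2\ka$.

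(ii) If $\bq$ is associated with $y$, then $\La_y=\La_\bq$.

(iii) If $\bq$ is regular of weight $\mu$, then $\La_\bq$ has the expansion \eqref{Cas} with $\nu=\mu$.
\end{lemma}

\begin{proof}
(i) In a base case, choose components of $\varphi$ of degrees $d_1<d_2$. With constants independent of $k$, the function $\varphi(u+\frac k2)\wedge\varphi(u-\frac k2)$ equals
\begin{equation}\label{Wk}
\mathrm{const}\cdot k\,u^{d_1+d_2-1}\Big(1+\frac{\mathrm{const}+k^2\big((d_2-d_1)^2+2-3d_1-3d_2\big)}{24u^2}+\cdots\Big).
\end{equation}
This proves the claim there; for $D_2$ it gives $c_k=k^2$. In general \eqref{rec} gives $c_{k+1}-2c_k+c_{k-1}=c'_k$.

(ii) The congruence \eqref{La2} follows from \eqref{chi}. For \eqref{La1} write
\[
\La_y(u)=\frac{s_{\ka+1}(u-\ka-\frac12)}{c\,d(u)\,q_0(u)\,q_0(u-\ka)},\qquad d(u)=(u-\tfrac\ka2)\prod_{i=1}^{2\ka-1}(u-\tfrac i2),
\]
where the factors with $i=\ka\pm1$ are omitted in type C. The numerator and $d$ both have parity $\eta$ under $u\mapsto\ka-u$. If $y(\frac{i+1}2)=\si^{i+1}y(-\frac{i+1}2)$, then the numerator at $u=\frac i2$ is a value of $s_{\ka-i}=0$. By (Q1) this applies to all $i$ in types B and D, and to $i\le\ka-2$ and $i=\ka$ in type C. Together with the parity, this shows that $d$ divides the numerator.

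(iii) Write $s_{\ka+1}(u-\frac{\ka+1}2)/s_\ka(u-\frac\ka2)=N+\gamma u^{-2}+\cdots$. Divide \eqref{rec} with $k=\ka$ by \eqref{rec} with $k=\ka-1$, both centred at $u$. With $A=\deg F_\ka=4\mu_1+2\ka-1\pm1$ we obtain
\[
\gamma=\gamma'+\tfrac14A(A-1)-\tfrac14(N-2)(2\ka-1)(2\ell+1-4m_1)-\tfrac12N(2\ka+1)m_1 .
\]
We have $\mu_1=\ell-m_1$ and $2\rho_1=N-1\mp1$. Induction, starting from \eqref{Wk}, gives
\[
\gamma=4(\mu,\mu+2\rho)-\tfrac12N(2\ka+1)\ell+\mathrm{const},
\]
with a constant depending only on $G$. The coefficient of $u^{-2}$ in $\La_y$ differs from $\gamma$ by a number depending only on $G$ and $\ell$. The resulting constant is the one in \eqref{Cas}, because $\bq=(1,\dots,1)$ gives the eigenvalue on $e_1^{\ot\ell}$.
\end{proof}

\subsection{Recovering a $Q$-vector from its eigenvalue}

Fix a bound on the degree, and let $\Ga$ be the Gram matrix of the coefficients of $y$. In type C we first split each coefficient into its two $\si$-components, so that $\Ga$ has two blocks. The matrix $\Ga$ is a linear function of finitely many $s_k$.

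\begin{prop}\label{P:Gram}
For normalised $Q$-vectors the following hold.

(i) $\Ga$ is given by a holomorphic function of $(\zeta,\La_y)$, which is real for real arguments.

(ii) The rank of $\Ga$ is $\dim E$, or possibly $\dim E-1$ in type D.

(iii) $\La_y$ determines $y$ up to the action of $H$.
\end{prop}

\begin{proof}
(i) The pair $(\zeta,\La_y)$ gives $s_\ka$ and $s_{\ka+1}$. By \eqref{chi} and (Q1),
\begin{equation}\label{interp}
\begin{gathered}
s_{k+1}(x)\equiv\chi_y(x+k+\hf)\,s_k(x)\mod p(x+k+\hf),\\
s_{k+1}(-\tfrac j2)=s_{k+1-j}(\tfrac j2)\qquad(2\le j\le n).
\end{gathered}
\end{equation}
For $k=\ka$ this determines $\chi_y$, since $s_\ka$ is coprime to the modulus. For $k>\ka$ these relations and their images under \eqref{mirror} determine $s_{k+1}$ modulo $\Pi_{k+1}$, where
\[
\Pi_k(x)=p(x+\hf)\,p(x+k-\hf)\prod_{j=2}^n(x+\tfrac j2)(x+k-\tfrac j2).
\]
Indeed, the displayed factors of $\Pi_{k+1}$ are pairwise coprime. We have $\deg s_{k+1}\le\deg s_\ka\le4\ell+2n=\deg\Pi_{k+1}$, and the coefficient of $x^{\deg s_\ka}$ in $s_{k+1}$ is $c_{k+1}$. Thus all $s_k$ are found by interpolation.

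(ii) By (Q3) the matrix $(s_{\ka+j-i}(x+i))_{0\le i,j<2\ka}$ is triangular with non-zero diagonal. So the rank is at least $2\ka$. This settles type C, and also type B, where the rank is even. In type D the matrix $(s_{i-j}(x+j)/s_\ka(x))_{0\le i,j\le2\ka}$ tends to $(c_{i-j})$ as $x\to\infty$. The limit is invertible, because $2\ka+1$ distinct translates of a polynomial of degree $2\ka$ span all polynomials of degree at most $2\ka$.

(iii) By (ii) the vectors defining $\Ga$ span $E$ or a non-degenerate hyperplane. Now use (i) and Witt's theorem.
\end{proof}

We will need a local form of this statement. Let $\Ga^0$ have rank as in (ii), and realise it by a polynomial $y^0$, whose coefficients (split as above) span $E^0\subseteq E$. Choose among them a basis of $E^0$. For a Gram matrix $\Ga$ near $\Ga^0$, let $b$ denote the independent entries of the corresponding rows. The Gram--Schmidt process gives an $E^0$-valued polynomial $y(b)$ near $y^0$ which has these rows and is holomorphic in $b$. The difference between $\Ga$ and the Gram matrix of $y(b)$ is a Schur complement of rank at most $\operatorname{codim}E^0$, so it has the form $aa^T$. Thus $\Ga$ is the Gram matrix of
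\begin{equation}\label{slice}
y(b,a)=y(b)+a(u)\,e^0 .
\end{equation}
Here $e^0$ is a unit normal to $E^0$, and $a(u)$ is the polynomial with coefficient vector $a$. The variables $a$ are absent if $E^0=E$.

\begin{lemma}\label{L:unique}
In type D, if $\bq$ and $\tilde\bq$ are regular solutions of dominant weights with $\La_\bq=\La_{\tilde\bq}$, then $\tilde\bq=\bq$ or $\tilde\bq=\bq^*$.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:Gram} both are associated with the same $y$. Let $\bq$ be obtained using $e$; for $D_2$ we take $e$ with $(e,y)=q_1q_2$. We claim that every isotropic $\tilde e$ with $\deg(\tilde e,y)\le\deg(e,y)$ is a multiple of $e$. The Lemma follows by applying the claim at each level to the solution of larger degree.

For $D_2$ the claim holds because, by dominance and \eqref{Wr}, the second component of $\varphi_i$ has larger degree than $q_i$. Let $n\ge3$. If $(e,\tilde e)=0$, let $e'$ be the component of $\tilde e$ in $E'$. By \eqref{QQ}, $\deg(e',y')\le4m_1-2\ell-2$. By dominance, the vector used for $\bq'$ gives degree at least $4m_1-2\ell$. So $e'=0$ by induction.

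Suppose that $(e,\tilde e)\ne0$ and put $S(x,x')=(y(x),y(x'))$. The plane spanned by $e$ and $\tilde e$ contributes to $S$ terms of total degree at most $4m_1\le4\ell<\deg s_\ka$. The rest of $S$ has a coefficient matrix of rank at most $2n-2$. Hence the top homogeneous part of $S$ has at most $2n-2$ monomials, since these give a triangular minor. But $S$ vanishes on the lines $x-x'=k$ for integers $|k|<\ka$, and doubly on the diagonal. Its top part is therefore divisible by $(x-x')^{2\ka}$, and by the Vandermonde determinant it has at least $2\ka+1=2n-1$ monomials. This is a contradiction.
\end{proof}

\section{Nested Bethe ansatz}

\subsection{Exchange relations}

Let $N\ge3$. Fix $v\in\C^m$ such that $(z,v)$ is separated, and put $q(u)=\prod_a(u^2-v_a^2)$. On $V'\ot V'$ define
\[
Y(x)=\frac{x+1}{x-1}\check R'(-x)=\frac1{x-1}\Big(xP+1\mp\frac{xQ'}{x+\ka'}\Big).
\]
Consider ordered tuples of \emph{rapidities} $\pm v_a$, of any length $k$, in which each index $a$ occurs at most once. Let $\mathcal F$ be the space of functions $A$ on these tuples, with values in $V'^{\ot k}$, such that
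\[
A(\dots,u',u,\dots)=Y(u-u')A(\dots,u,u',\dots).
\]
In the formulas below $v_1,v_2$ stand for arbitrary rapidities, $z$ is a single inhomogeneity, and we abbreviate $x=v_1-v_2$ and $\la_a=v_a-z+\frac12$. Put
\[
\vartheta(x)=\frac{x+\ka'}x,\quad\mathsf n=1\qquad\text{or}\qquad\vartheta(x)=\frac{(x-1)(x+\ka')}x,\quad\mathsf n=v_1+v_2-2z
\]
in the orthogonal or symplectic case, respectively. Contracting two adjacent factors gives a function $A^\circ=\langle A(\dots,v_1,v_2,\dots)\rangle/\vartheta(x)$, which is symmetric in $v_1,v_2$.

Let $D(z)$ multiply $A$ by $\prod_a(1-\la_a^{-1})$, the product being over the rapidities present. For $w\in V'$ put
\[
(C_wA)(\dots)=\sum_{v_1}\big((w,\cdot)\ot1\big)A(v_1,\dots).
\]
Define $L(z)=e_1\ot D+L'+e_N\ot L''\in V\ot\mathrm{End}\,\mathcal F$ by
\[
L'A=D\sum_{v_1}\frac{A(v_1,\dots)}{\la_1},\qquad L''A=-D\sum_{\{v_1,v_2\}}\frac{\mathsf n\,A^\circ(v_1,v_2,\dots)}{\la_1\la_2}.
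\]
In $L'$ the first tensor factor of $A$ is regarded as lying in $V'\subset V$. The second sum is over unordered pairs. Thus a site absorbs zero, one or two rapidities.

\begin{lemma}\label{L:exch}
We have $\check R_{12}(z_2-z_1)L_2(z_2)L_1(z_1)=L_2(z_1)L_1(z_2)$.
\end{lemma}

\begin{proof}
The operators $X_w=e_1(w,\cdot)\mp w(e_1,\cdot)$ lie in the Lie algebra of $G$. We first show that $X_wL=[L,C_w]$. The $e_1$-component is the immediate identity $(w,L')=[D,C_w]$. The $V'$-component follows from
\[
\la_1P-\la_2+1+(\la_2P-\la_1+1)Y(x)=\pm\,\mathsf n\,Q'/\vartheta(x).
\]
The $e_N$-component is $[L'',C_w]=0$. Since $(1-P)(1+Y(x))$ is a multiple of $Q'$, the operators $C_w$ and $C_{w'}$ commute when $(w,w')=0$. The Jacobi identity then gives $w'\ot[L'',C_w]=w\ot[L'',C_{w'}]$, which proves the claim when $\dim V'$ is large. On a given triple of rapidities $[L'',C_w]$ is a combination of three contractions whose coefficients are rational in $\ka'$. The contractions are independent for large $\dim V'$. So the coefficients vanish identically, and the claim holds in every dimension.

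Let $\Delta$ be the difference of the two sides in the Lemma, and let $\Delta_k$ be its part which absorbs $k$ rapidities. We have $(X_w\ot1+1\ot X_w)\Delta=[\Delta,C_w]$. Hence the lowest non-zero $\Delta_k$ takes values in the common kernel of the $X_w$ in $V\ot V$. This kernel is spanned by $e_1\ot e_1$, $e_1\wedge V'$ and $\Omega$. It therefore suffices to check that $\Delta_0$, $\Delta_1$ and $\langle\Delta_2\rangle$ vanish.

Put $u=z_2-z_1$. Clearly $\Delta_0=0$. Next, $(uP-1)/(u-1)$ interchanges $z_1$ and $z_2$ in the vector $(v_1-z_2+\frac12)\,w\ot e_1+(v_1-z_1-\frac12)\,e_1\ot w$, so $\Delta_1=0$. Finally, the contribution of a pair $\{v_1,v_2\}$ to $\langle L_2(z_2)L_1(z_1)A\rangle$ is $-D(z_1)D(z_2)A^\circ/\prod_{a,k}(v_a-z_k+\frac12)$ times
\[
(u-1)(u-\ka)\qquad\text{or}\qquad(u-\ka)\big((v_1-z_1)(v_2-z_2)+(v_1-z_2)(v_2-z_1)+\hf\big).
\]
The eigenvalue of $\check R(u)$ on $\Omega$ is $\frac{(u+1)(u+\ka)}{(u-1)(u-\ka)}$ or $-\frac{u+\ka}{u-\ka}$, respectively. Hence $\langle\Delta_2\rangle=0$.
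\end{proof}

\subsection{Bethe vectors}

Let $\psi'$ be a wave function for $V'$ on $W_mv$ with multiplier $\chi'$. Define $A\in\mathcal F$, supported on tuples of length $m$, by
\[
A(v)=\prod_a\frac1{v_a\,q_0(v_a-\frac12)}\prod_{a<b}\Big(1-\frac1{v_a-v_b}\Big)\Big(1-\frac1{v_a+v_b}\Big)\,\psi'(v).
\]
Evaluating on the empty tuple, set
\begin{equation}\label{psi}
\psi(z)=\prod_kq(z_k+\hf)q(z_k-\hf)\cdot\big(L_\ell(z_\ell)\cdots L_1(z_1)A\big)(\varnothing)\in M .
\end{equation}

\begin{prop}\label{P:step}
If \eqref{BE1} holds, then $\psi$ is a wave function with multiplier $q(u+\frac12)/q(u-\frac12)$. If moreover $\ell\ge m$, the point $(v,z_1,\dots,z_m)$ is generic and $\psi'\ne0$, then $\psi\ne0$.
\end{prop}

\begin{proof}
The exchange relations follow from Lemma~\ref{L:exch}. The function $\tilde A=A\prod_aq_0(v_a-\frac12)$ is odd in its last argument, and \eqref{BE1} says that $A$ is odd in its first argument. We will use the sum over the four choices of signs of $v_1,v_2$,
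\[
J(z)=\sum\frac{\vartheta(v_1+v_2)\,\mathsf n\,(v_1+z+\frac12)(v_2+z+\frac12)}{v_1v_2}.
\]
It equals $4$ in the orthogonal case and $4v_1^2+4v_2^2-8z^2-2$ in the symplectic case, so it is even in $z$.

Express $\psi$ through $\tilde A$. A rapidity $v_a$ absorbed before the last site contributes the factor $(v_a+\frac12)^2-z_\ell^2$, which is even in $z_\ell$. One absorbed at the last site contributes $v_a+z_\ell+\frac12$ there, and a factor even in $v_a$ at each earlier site. If the last site absorbs one rapidity, the sum over its sign does not depend on $z_\ell$. If it absorbs two, oddness and symmetry force $\tilde A^\circ$ to be $\vartheta(v_1+v_2)/(v_1v_2)$ times a quantity independent of their signs. The sum over the signs is then a multiple of $J(z_\ell)$. Hence $\psi$ is even in $z_\ell$.

In the same way $q(z_1-\frac12)L(z_1)A$ is even in $z_1$. Here a passing rapidity contributes $z_1^2-(v_a-\frac12)^2$ and a single absorbed one gives a constant. An absorbed pair has $A^\circ$ proportional to $\vartheta(-v_1-v_2)/(v_1v_2)$ and gives a multiple of $J(-z_1)$. The remaining factor $q(z_1+\frac12)$ in \eqref{psi} produces the multiplier.

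For the last claim, omit the prefactor in \eqref{psi} and take the component in $V'^{\ot m}\ot e_1^{\ot(\ell-m)}$. The exchange relations and oddness in the first argument determine $A$ from $A(v)$. So this component is obtained from $A(v)$ by a matrix which is rational in $(v,z_1,\dots,z_m)$. A pole at $z_a=v_a+\frac12$ requires $v_a$ to reach site $a$. The iterated residue at these $m$ poles is thus a non-zero multiple of the identity, and the matrix is generically invertible.
\end{proof}

In type D let $\varsigma\in G$ be the reflection interchanging $e_n$ and $e_{n+1}$.

\begin{prop}\label{P:exist}
For every regular solution $\bq$ the function $\La_\bq$ is an eigenvalue. If the weight $\mu$ of $\bq$ is dominant, it has an eigenvector which is a highest vector of weight $\mu$. If in addition the type is D, $\mu_n=0$ and $\bq\ne\bq^*$, there are such eigenvectors in both eigenspaces of $\varsigma$.
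\end{prop}

\begin{proof}
Suppose first that we are not in a base case. By induction $\La_{\bq'}$ is an eigenvalue for $V'$ with inhomogeneities $v_{1a}$. Move these and $z$ slightly to very general values, and call the new roots $v_a$. By continuity and Lemma~\ref{L:wave} there is a wave function $\psi'\ne0$ whose multiplier is close to $\chi_{\bq'}$. So \eqref{BE1} holds approximately.

We make it exact by putting distant sites in front of the chain. First take $m$ sites with large very general inhomogeneities. Take the remaining ones to be the zeros of an even polynomial $\varpi$ of a fixed large degree. We require that $\varpi(0)=\varpi(v_a-\frac12)=1$, and that $\varpi(v_a+\frac12)$ is the number close to $1$ which makes \eqref{BE1} hold. The squares of these interpolation points stay distinct, so $\varpi$ can be chosen close to $1$. A very general such $\varpi$ keeps all parameters separated.

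Proposition~\ref{P:step} now gives a unit eigenvector of the long chain, which has a fixed number $\ell'$ of additional sites. Let the perturbation tend to zero and the new inhomogeneities to infinity. The transfer matrix tends to $1\ot t(u)$. Along a subsequence the eigenvectors converge to a vector $\Psi\ne0$. Its eigenvalue satisfies \eqref{La2} with $\chi=\chi_\bq$, so it is $\La_\bq$.

If $\mu$ is dominant, we may choose $\psi'$ of weight $(\mu_2,\dots,\mu_n)$, and in the last case of either $\varsigma$-parity. The map $\psi'\mapsto\psi$ commutes with the isometries of $V'$. So $\Psi$ has weight $\mu+\ell'\epsilon_1$ and the same parity. Its components in $M$ lie in summands with highest weights $\nu\ge\mu$. By Lemma~\ref{L:eig}(iii) we have $(\nu,\nu+2\rho)=(\mu,\mu+2\rho)$, whence $\nu=\mu$. Thus $\Psi$ is the product of $e_1^{\ot\ell'}$ and a highest vector of weight $\mu$.

The same argument covers $B_1$ and $C_1$. For $B_1$ the space $V'$ is a line, $\check R'(x)=\frac{(x+1)(x-1/2)}{(x-1)(x+1/2)}$, and \eqref{BE1} is \eqref{BE}. For $C_1$ apply Proposition~\ref{P:step} in an orthogonal case with $N\ge5$ and $\psi'=e_2^{\ot m}$. Then $\psi$ takes values in $\mathrm{span}(e_1,e_2)^{\ot\ell}$, where $\check R(u)$ acts as the matrix $\check R(2u)$ of type $C_1$. For $C_1$ the regularity conditions are needed only modulo $\frac12\Z$.

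For $D_2$ we have $V=\C^2\ot\C^2$ and $\varsigma$ is the flip. Up to a scalar, $t(u)$ is the tensor square of the transfer matrix of type $C_1$ at $(2u,2z)$. So we use $\psi_1\ot\psi_2$, where $\psi_i$ corresponds to $q_i$. If $q_1\ne q_2$ have the same dominant weight, their multipliers differ modulo $q_0$, since their discrete Wronskian is non-zero of degree less than $2\ell$. Hence both vectors $\psi_1\ot\psi_2\pm\psi_2\ot\psi_1$ are non-zero.
\end{proof}

\subsection{Generic chains}\label{sec:generic}

From now on $n\ge2,3,4$ in types B, C, D, respectively. We quote the following from \cite[Sections 2, 4 and 5]{LMV}. For generic $\tau_{01},\dots,\tau_{0\ell}$ and any dominant $\mu$, the Gaudin equations
\begin{equation}\label{Gaudin}
\sum_{(j,b)\ne(i,a)}\frac{(\al_i,\al_j)}{\tau_{ia}-\tau_{jb}}=0\qquad(1\le i\le n)
\end{equation}
have a set of isolated solutions whose Bethe vectors form a basis of the highest vectors of weight $\mu$ in $M$. In types B and C the joint spectrum of the Gaudin Hamiltonians on the highest vectors is simple. In those types the solutions are therefore distinguished by the numbers $\sum_a(\tau_{0k}-\tau_{1a})^{-1}$.

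Call $\zeta$ \emph{transcendental} if its coordinates are algebraically independent over $\mathbb Q$.

\begin{prop}\label{P:generic}
Let $\zeta$ be transcendental. Then $t(u)$ is diagonalisable, and every eigenvalue on a summand of highest weight $\mu$ is $\La_\bq$ for a regular solution of weight $\mu$. Every eigenspace is an irreducible $G$-module or, in type D only, a sum $U\oplus(U\ot\det)$ of two non-isomorphic irreducible modules.
\end{prop}

\begin{proof}
After a translation we may assume that no $\tau_{ia}$ vanishes. Substitute $v_{ia}=\sqrt{\tau_{ia}}/\varepsilon$. As $\varepsilon\to0$, the function $\varepsilon^{-1}\log B_{ia}$ tends to $2\sqrt{\tau_{ia}}$ times the left side of \eqref{Gaudin}. Isolated solutions persist, so for small $\varepsilon$ we obtain as many distinct solutions of \eqref{BE} of dominant weight as $M$ has independent highest vectors. Each regularity condition excludes one value of a quantity that tends to infinity with $\varepsilon^{-1}$. It therefore fails only on a proper analytic subset of the parameters. In types B and C the functions $\La_\bq$ are distinct, because $\varepsilon^{-1}\log\chi_\bq(z_k)\to2\sqrt{\tau_{0k}}\sum_a(\tau_{0k}-\tau_{1a})^{-1}$.

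These properties thus hold for one transcendental $\zeta$, and so for all of them by applying automorphisms of $\C$. In type D, Lemma~\ref{L:unique} shows that different pairs $\{\bq,\bq^*\}$ have different eigenvalues. Now Proposition~\ref{P:exist} provides a basis of the highest vectors of $M$. In types B and C, and when $\bq=\bq^*$, the eigenspace contains one of them. Otherwise it contains two. These generate one irreducible $O_N$-module if $\mu_n\ne0$, and $U\oplus(U\ot\det)$ if $\mu_n=0$.
\end{proof}

\section{Spectrum of the transfer matrix}

\subsection{Completeness}

We can now prove the first main theorem.

\begin{thrm}\label{T:complete}
Let $q_0$ be non-resonant. For a rational function $\La$ the following are equivalent:
\begin{itemize}
\item[(i)] $\La$ is an eigenvalue of $t(u)$;
\item[(ii)] $\La=\La_\bq$ for a regular solution $\bq$ of the Bethe equations;
\item[(iii)] $\La=\La_y$ for a normalised $Q$-vector $y$.
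\end{itemize}
The map $y\mapsto\La_y$ is a bijection from the set of $H$-orbits of normalised $Q$-vectors onto the spectrum.
\end{thrm}

\begin{rmk}
The weight of $\bq$ in (ii) is not required to be dominant. This is why singular solutions are not needed, even for the homogeneous chain.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{T:complete}]
By Proposition~\ref{P:nest} and Lemma~\ref{L:eig}, (ii) and (iii) are equivalent. They imply (i) by Proposition~\ref{P:exist}. Injectivity is Proposition~\ref{P:Gram}(iii).

An eigenvalue $\La$ at $\zeta$ is a limit of eigenvalues at transcendental points. By Propositions~\ref{P:generic} and~\ref{P:nest} these come from normalised $Q$-vectors of bounded degree. By Proposition~\ref{P:Gram}(i) their Gram matrices converge to some $\Ga^0$. The identities used to prove Proposition~\ref{P:Gram}(ii) survive in the limit, so $\Ga^0$ has the rank stated there. By Witt's theorem we may take the $Q$-vectors in the form \eqref{slice}, and they then converge. The limit satisfies (Q1)--(Q3) with $c=1$, and it has no zeros since $\ka\ge1$. This proves (iii).
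\end{proof}

\subsection{Reality}

Fix $z^0\in(i\mathbb R)^\ell$, with coefficients $\zeta^0$. Let $\mathcal O$ be a small neighbourhood of $\zeta^0$ in $\mathbb R^\ell$. We take it so small that $|\mathrm{Re}\,z_k|<\frac18$ for $\zeta\in\mathcal O$; the $z_k$ need not be imaginary. By a \emph{real chain} we mean a chain with $\zeta\in\mathcal O$, preceded by any number of further sites with imaginary inhomogeneities. All real chains are non-resonant.

\begin{lemma}\label{L:real}
If $\mathcal O$ is small enough, all eigenvalues of real chains are real for real $u$.
\end{lemma}

\begin{proof}
Since $P$ and $Q$ are Hermitian, $t(u;z)^\dagger=t(u;-\bar z)$ for real $u$. Arrange $z^0$ so that $\mathrm{Im}\,z^0_1\ge\dots\ge\mathrm{Im}\,z^0_\ell\ge0$. Its stabiliser in $W_\ell$ is then generated by simple reflections. For $\zeta\in\mathcal O$ choose $z$ near $z^0$. Then $-\bar z$ is obtained from $z$ by an element of this stabiliser. So $t^\dagger\mathcal J=\mathcal Jt$, where $\mathcal J$ is a product of matrices $\check R$ with small arguments and does not involve the further sites. Since $\check R(0)=1$, we may assume that $\|\mathcal J-1\|<1$. For an eigenvector $\psi$ we obtain $(\La-\bar\La)\,\psi^\dagger\mathcal J\psi=0$, and $\psi^\dagger\mathcal J\psi\ne0$.
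\end{proof}

By Proposition~\ref{P:Gram}(i), the Gram matrices of real chains are real.

\begin{lemma}\label{L:sign}
In type D, every Gram matrix of a real chain has at most $n$ positive and at most $n$ negative eigenvalues.
\end{lemma}

\begin{proof}
The claim is equivalent to the same bound for all finite matrices $(s_{i-j}(x+j))_{i,j}$ with $x$ real. It is therefore preserved under pointwise limits of the $s_k$. Let $\La$ occur on a summand of highest weight $\mu$. We use induction on the number of zero coordinates of $\mu$.

If $\mu_n\ne0$, we may assume by continuity that the parameters are transcendental. Then $\La=\La_\bq$ with $\bq$ of weight $\mu$. The conjugate solution has the same eigenvalue and weight, while $\bq^*$ has a different weight. So $\bq$ is real by Lemma~\ref{L:unique}, and Remark~\ref{R:real} applies.

Otherwise let $\mu_j$ be the first zero coordinate. Put a site with inhomogeneity $\omega\to i\infty$ in front of the chain, so that $q_0$ is replaced by $(1-u^2/\omega^2)q_0$. The new transfer matrix tends to $1\ot t(u)$. It therefore has eigenvalues $\La^\omega\to\La$ on summands of highest weight $\mu+\epsilon_j$. The claim holds for these by induction, so it suffices to show that $s_k^\omega\to s_k$.

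The functions $f_k^\omega=s^\omega_k/\Pi^\omega_k$ vanish at infinity. They have poles at fixed points, and four simple poles at bounded distance from $\pm\omega$. We show by induction on $k\ge\ka+1$ that the polar parts at the fixed points tend to those of $s_k/\Pi_k$, and that the four distant residues stay bounded. This gives $s_k^\omega\to s_k$ locally uniformly.

The multipliers $\chi^\omega(\pm\omega)$ tend to $1$, since the operator \eqref{K} does. So the statement holds for $f^\omega_{\ka+1}$, which is $\La^\omega(x+\ka+\frac12)$ times a fixed rational function vanishing at infinity. In the inductive step, convergence at the fixed points follows from \eqref{interp}. At $x_0=\pm\omega-k-\frac12$ the residue of $f^\omega_{k+1}$ is
\[
\chi^\omega(\pm\omega)\,f^\omega_k(x_0)\,\Pi^\omega_k(x_0)\big/\partial_x\Pi^\omega_{k+1}(x_0).
\]
The last ratio tends to $-1$. The value $f_k^\omega(x_0)$ is bounded, because $x_0$ is at distance at least $1$ from the poles of $f^\omega_k$. The other two residues are given by \eqref{mirror}.
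\end{proof}

\subsection{The Yang--Yang function}

Fix an eigenvalue $\La^0$ at $\zeta^0$, with normalised $Q$-vector $y^0$, and use the degree bound from the proof of Theorem~\ref{T:complete}. Let $\mathcal Y$ be the germ of the reduced analytic set of all $(\zeta,b,a)$ for which \eqref{slice} is a normalised $Q$-vector. It is stable under $a\mapsto-a$. By Theorem~\ref{T:complete} and Proposition~\ref{P:Gram}, the orbits of this involution correspond bijectively to the points of the spectrum near $(\zeta^0,\La^0)$.

\begin{lemma}\label{L:YY}
There are holomorphic functions $\Phi,\pi_1,\dots,\pi_\ell$ of $(\zeta,b,a)$, even in $a$, such that
\begin{itemize}
\item[(i)] all coefficients of the form $d\Phi-\sum_j\pi_j\,d\zeta_j$ vanish on $\mathcal Y$;
\item[(ii)] on $\mathcal Y$, both $b$ and $aa^T$ are holomorphic functions of $(\zeta,\pi)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mu(y)$ be the weight obtained from very general choices in Proposition~\ref{P:nest}(i); these choices maximise the degrees. We first show that $\mu(y)$ is constant near $y^0$. Given a sequence in $\mathcal Y$ tending to $y^0$, make choices that are very general for all its members and for $y^0$. Degrees can only drop in the limit. So eventually $\mu(y)=\mu(y^0)-\beta$, where $\beta$ is a non-negative combination of simple roots. By Lemma~\ref{L:eig}(iii) the number $|\mu(y)+\rho|^2$ is continuous in $y$, and its values are discrete. Thus eventually $(\beta,\beta)=2(\beta,\mu(y^0)+\rho)\le0$, so $\beta=0$.

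Now fix very general choices for $y^0$. For nearby $y\in\mathcal Y$ they give polynomials of the same degrees, and hence regular solutions. At every level the zeros of $(e,y)$ are simple; in the base cases $D_2$ and $C_1$ this polynomial is $q_1q_2$ and $q_1(u+\frac12)q_1(u-\frac12)$. So the Bethe roots $v_{ia}$ are holomorphic functions on $\mathcal Y$.

Regard $z$ and $v$ as independent variables and consider
\[
\Theta=\sum_k\log\chi_\bq(z_k)\,dz_k-\sum_{i\ge1}\sum_a\log B_{ia}\,dv_{ia}.
\]
Choose $\log B_{ia}$ to vanish at the base point, and $\log\chi_\bq$ to be odd near the zeros of $q_0$. The form $\Theta$ is closed, because
\[
\partial_{x'}\log\frac{(x+\beta)^2-x'^2}{(x-\beta)^2-x'^2}
\]
is symmetric in $x$ and $x'$ for any number $\beta$. Its first sum equals $\sum_j\pi_j\,d\zeta_j$, where
\[
\pi_j=-\frac12\sum_{q_0(u)=0}\Res\frac{u^{2\ell-2j}\log\chi_\bq(u)}{q_0(u)}\,du
\]
is holomorphic in $(\zeta,v)$. Hence $\Theta=d\Phi$ for a holomorphic function $\Phi(\zeta,v)$ near the base point.

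Extend the functions $v_{ia}$ from $\mathcal Y$ to the ambient space, pull back $\Phi$ and $\pi$, and average over $a\mapsto-a$. On $\mathcal Y$ the $\pi_j$ depend only on $(\zeta,\chi_y)$ and are already even. Since $\log B_{ia}=0$ on $\mathcal Y$, we obtain (i). The pair $(\zeta,\pi)$ determines the odd function $\log\chi_\bq$ modulo $q_0$ holomorphically, and hence it determines $\La_\bq$. Proposition~\ref{P:Gram}(i) gives (ii).
\end{proof}

\subsection{Simplicity of the spectrum}

This is the second main theorem.

\begin{thrm}\label{T:simple}
Let $z\in(i\mathbb R)^\ell$; for instance $z=0$. Then $t(u)$ is diagonalisable. Every eigenspace is an irreducible $G$-module or, in type D only, a sum $U\oplus(U\ot\det)$ of two non-isomorphic irreducible modules. The number of eigenspaces of each isomorphism type does not depend on $z$. In particular, $t(u)$ has simple spectrum on $\mathrm{Hom}_G(U,M)$ for every irreducible $G$-module $U$.
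\end{thrm}

\begin{proof}
Take $z^0=z$. The operators $t(u)$ are Hermitian for real $u$, so they are diagonalisable. We show that for a generic direction $\dot\zeta\in\mathbb R^\ell$ only one eigenvalue on the line $\zeta^0+\tau\dot\zeta$ tends to a given $\La^0$ as $\tau\to0$. The line can be chosen to contain transcendental points arbitrarily close to $\zeta^0$. The eigenspace of $\La^0$ is then isomorphic, as a $G$-module, to a single eigenspace at such a point, and the Theorem follows from Proposition~\ref{P:generic}.

\emph{Step 1: holomorphic arcs.} On any real line the eigenvalues are Puiseux series in $\tau$. By Lemma~\ref{L:real} all their branches are real for both signs of $\tau$, so they are power series. Hence $b$ and $aa^T$ are holomorphic in $\tau$. If the variables $a$ are present, $aa^T$ is the Schur complement of a real block of size $2n-1$ and constant signature. By Lemma~\ref{L:sign} this signature is $(n,n-1)$ or $(n-1,n)$, and $aa^T$ is semidefinite with a sign independent of $\tau$. Its diagonal entries therefore vanish to even order, and $a$ can be chosen holomorphic. Thus every branch through $\La^0$ lifts to a holomorphic arc in $\mathcal Y$. There is at least one such arc for each $\dot\zeta$.

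\emph{Step 2: first order.} Centre all coordinates at the base point. By Step 1, $d\zeta$ maps the Zariski tangent space of $\mathcal Y$ onto $\C^\ell$. Keep $\zeta$ and enough of the variables $b$ and $a$ to form coordinates on this tangent space. On $\mathcal Y$ the discarded variables are holomorphic functions of the remaining ones, even or odd in $a$ respectively. Substituting these functions preserves Lemma~\ref{L:YY}. The ideal $I$ of $\mathcal Y$ now lies in $\mathfrak m^2$, where $\mathfrak m$ is the maximal ideal at the origin.

Suppose that a variable $b_i$ remains. By Lemma~\ref{L:YY}(i), both $\partial_{b_i}\Phi$ and $\pi_j-\partial_{\zeta_j}\Phi$ lie in $\mathfrak m^2$. Therefore
\[
\partial_{b_i}\pi_j(0)=\partial_{\zeta_j}\partial_{b_i}\Phi(0)=0 .
\]
By Lemma~\ref{L:YY}(ii), $b_i$ is congruent modulo $\mathfrak m^2$ to a function of $(\zeta,\pi)$. Differentiating in $b_i$ at the origin gives $1=0$. So no variables $b$ remain. If no variables $a$ remain either, the branch is unique. This completes the proof in types B and C.

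\emph{Step 3: second order.} Since $\Phi$ is even in $a$,
\[
\Phi=\Phi_0(\zeta)+\hf\,a^T\mathsf H(\zeta)\,a+O(|a|^4),
\]
with $\mathsf H$ symmetric. We have $\mathsf H(0)=0$ because $\partial_a\Phi\in\mathfrak m^2$. Let $\mathsf H_1$ be the linear part of $\mathsf H$, and choose $\dot\zeta$ so that $\mathsf H_1(\dot\zeta)$ has maximal rank. Then
\begin{equation}\label{iso}
x^T\mathsf H_1(\zeta)\,x'=0\qquad\text{for all }\zeta\text{ and all }x,x'\in\ker\mathsf H_1(\dot\zeta),
\end{equation}
since otherwise adding a small multiple of $\zeta$ to $\dot\zeta$ would raise the rank.

Suppose that two different branches give arcs $a(\tau)$ and $\tilde a(\tau)$. Then $a_\pm=a\pm\tilde a$ are both non-zero. The odd function $\partial_a\Phi$ vanishes at $a$ and at $\pm\tilde a$, and both arcs are $O(\tau)$. Subtracting gives
\[
\big(\tau\mathsf H_1(\dot\zeta)+O(\tau^2)\big)a_\pm=0 .
\]
So the leading coefficients of $a_+$ and $a_-$ lie in $\ker\mathsf H_1(\dot\zeta)$.

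On $\mathcal Y$ we have $\pi_j=\partial_{\zeta_j}\Phi$. The difference of the values of an even function at $a$ and $\tilde a$ vanishes when $a_+=0$ and when $a_-=0$. It is therefore a combination of products of their coordinates. It follows that
\[
\pi_j(a)-\pi_j(\tilde a)=\hf\,a_+^T\big(\partial_{\zeta_j}\mathsf H_1\big)a_-+o(|a_+||a_-|)=o(|a_+||a_-|),
\]
where the last step uses \eqref{iso}. By Lemma~\ref{L:YY}(ii) the same estimate holds for
\[
aa^T-\tilde a\tilde a^T=\hf\big(a_+a_-^T+a_-a_+^T\big).
\]
But the symmetric product of two non-zero vectors is non-zero, so this matrix has exact order $|a_+||a_-|$. This contradiction shows that the branch is unique.
\end{proof}

\begin{crl}
Let $z\in(i\mathbb R)^\ell$. In types B and C the operators $t(u)$ generate a maximal commutative subalgebra of $\mathrm{End}_G(M)$, and the number of $H$-orbits of normalised $Q$-vectors equals the number of irreducible summands of $V^{\ot\ell}$. \qed
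\end{crl}

\begin{rmk}
For $z=0$ the commuting family contains the Hamiltonian
\[
\sum_{k=1}^{\ell-1}\big(P_{k,k+1}\mp\ka^{-1}Q_{k,k+1}\big),
\]
obtained from the derivative of $u^{2\ell}t(u)$ at $u=0$ as in \cite{Sk}. By Theorem~\ref{T:complete} all its energy levels come from regular solutions of the Bethe equations. By Theorem~\ref{T:simple} the higher conserved charges resolve every degeneracy within a multiplicity space.
\end{rmk}

\end{document}
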